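\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fg}{\mathfrak g}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\BdR}{\mathbb B_{\mathrm{dR}}^+}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Gal}{Gal}
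\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\diag}{diag}

\title{Characteristic cycles and mod~$p$ cohomology for inner forms of~$\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the characteristic cycle of Hecke eigenspaces in the mod~$p$ cohomology of a definite quaternion algebra over a totally real field, at a $p$-adic place~$v$ of arbitrary ramification where the algebra may or may not be split.
Under Taylor--Wiles and smoothness hypotheses, it is an explicit multiple of a complete intersection of $2[F_v:\bQ_p]$ quadrics.
This refines the computation of the Gelfand--Kirillov dimension by Dotto and Le Hung.
\end{abstract}

\maketitle
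\tableofcontents

\section{Introduction.}

Let $p$ be an odd prime, let $v$ be a $p$-adic place of a totally real field~$F$, and let $D/F$ be a totally definite quaternion algebra.
Put $K=F_v$ and $d=[K:\bQ_p]=ef$, where $e$ is the ramification index.
Let $\pi$ be the space of algebraic modular forms for $D^\times$ over a large finite field~$\bF$ of characteristic~$p$, with infinite level at~$v$ and fixed data away from~$v$.
Let $\fm$ be a maximal ideal of the Hecke algebra with $\pi[\fm]\neq0$, and let $\bar r$ be its Galois representation.

Dotto and Le Hung~\cite[Theorem~1.1]{DLH}, extending~\cite{BHHMS1,HW1,HW2}, prove that $\pi[\fm]$ has Gelfand--Kirillov dimension~$d$.
They assume that $p>5$ is unramified in~$F$, that $\bar r$ is generic at the $p$-adic places ($9$-generic at~$v$), and that the level is minimal, together with Taylor--Wiles and smoothness hypotheses.
The Gelfand--Kirillov dimension is the dimension of an algebraic cycle.
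In this paper we compute the cycle itself, and we allow $K$ to be any $p$-adic field.

Present $D_v$ by generators $\Theta,j$ with $\Theta^2=\varpi_K$ a uniformizer, $j^2=\zeta\in\cO_K^\times$ and $j\Theta=-\Theta j$.
Thus $D_v$ is split if and only if $\zeta$ is a square.
Let
\[
H=\exp\bigl(p^2(\cO_K\Theta\oplus\cO_K\Theta j\oplus\cO_K\varpi_Kj)\bigr).
\]
The ring $\bF\ps H$ has a filtration of Iwahori type, recalled in Section~\ref{filtrations}.
Its graded ring~$B$ is the polynomial ring on the $3d$ coefficients of polynomials $P_\iota,Q_\iota,W_\iota$ of degree $<e$ in a variable~$X$, indexed by the embeddings $\iota:k_K\to\bF$ of the residue field.
Sorgdrager's \emph{Casimir ideal} $J\subset B$ (see~\cite{Sor,Zha2}) is generated by the $2d$ coefficients of the polynomials
\[
\Phi_\iota=W_\iota^2+X\bigl(\iota(\zeta)P_\iota^2-Q_\iota^2\bigr).
\]
For a finite $B$-module $N$ of dimension at most~$d$, write $\cZ(N)$ for the sum of the $d$-dimensional components of its support, counted with their lengths.
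Let $\mu\geq1$ be the multiplicity away from~$v$ of a classical eigenform lifting~$\fm$ (Section~\ref{notation}); it equals one at minimal level.
Finally, let $\cR_m$ be the order $\cO_K[\Theta]\oplus p^m\cO_K[\Theta]j$.

\begin{thm}\label{main}
Let $p>5$. Assume either the hypotheses of~\cite[Theorem~1.1]{DLH}, or the following:
\begin{enumerate}
\item $\bar r|_{\Gal_{F(\zeta_p)}}$ is absolutely irreducible;
\item $H^2(\Gal_K,\ad^0\bar r)=0$;
\item the local deformation rings $R_w$ for $w\neq v$, defined in Section~\ref{notation}, are formally smooth.
\end{enumerate}
Then $\gr\pi[\fm]^\vee$ has support $\Spec B/J$, and
\[
\cZ(\gr\pi[\fm]^\vee)=p^{2d}\mu\cdot\cZ(B/J).
\]
Moreover, if $m$ is large enough, then $\dim_\bF\pi[\fm]^{1+p^n\cR_m}=4^d\mu\,p^{nd}$ for all $n\geq2$.
\end{thm}

The factor $p^{2d}$ only reflects the choice of~$H$.
When $K$ is unramified, $\cZ(B/J)$ consists of $2^f$ linear subspaces, each of multiplicity~$2^f$.
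Without local hypotheses we do not determine the cycle, but we obtain the following.

\begin{thm}\label{general}
Let $p$ be odd, and assume only~(1).
Then a power of~$J$ kills $\gr\pi[\fm]^\vee$, and $\pi[\fm]^\vee$ is finitely generated of rank at least $4^d\mu\,p^{2d}$ over the Iwasawa algebra of $T_0=\exp(p^2\cO_K\Theta)\cong\bZ_p^d$.
In particular, $\pi[\fm]$ has Gelfand--Kirillov dimension~$d$.
\end{thm}

\begin{rmk}
For unramified~$K$ and generic~$\bar r$, the graded module of $\pi[\fm]^\vee$ is studied in~\cite{BHHMS2,BHHMS3} when $D_v$ is split, and in~\cite{Zha1} when it is not.
For general~$K$, Sorgdrager~\cite{Sor} proves annihilation by a power of~$J$ for reductions of Banach representations with an infinitesimal character, and points out that this does not apply to $\pi[\fm]$ unless the patched module is already known to be flat.
Zhao~\cite{Zha2} shows that such annihilation implies finite generation over $\bF\ps{T_0}$, and positive rank for infinite-dimensional modules.
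These results do not say which components of $\Spec B/J$ occur, or with what multiplicity.
For restrictions to tori see also~\cite{CW}.
\end{rmk}

The proof of Theorem~\ref{main} has three parts.
First, we extend Sorgdrager's argument to families, by using a filtration in which $p$ is much smaller than the Hecke variables, and these are much smaller than the group variables.
This bounds the support, and implies that the patched module is flat.

Second, we show that the cycle is proportional to $\cZ(B/J)$.
The scheme $\Spec B/J$ is the zero fibre of a Hitchin map with irreducible general fibre.
We find a curve through~$\fm$, in the special fibre of the deformation space, along which the cycle moves into a general fibre.
The curve comes from a version of the Quillen lemma of Ardakov and Wadsley~\cite{AW}.

Third, we find the constant by counting eigenvectors for the torus $K(\Theta)^\times$ at a classical point, reducing to the theorem of Tunnell and Saito one embedding of~$K$ at a time.
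The geometric input adapts the construction of highest weight vectors by Howe and Pan~\cite{How,Pan1} and Pan's factorization of the Fontaine operator~\cite{Pan2}; see also~\cite{DRC,QS,LSW}.
We need vectors that are not algebraic at the other embeddings, so we give a direct proof.

\subsection{Notation and preliminaries.}\label{notation}
Let $E/\bQ_p$ be a finite extension, which we enlarge freely, with ring of integers~$\cO$, uniformizer~$\varpi$ and residue field~$\bF$.
Let $\Sigma$ be the set of embeddings $K\to E$, and put $T=K(\Theta)^\times$.
Then $T_0\cap K^\times=1$ and $[T:T_0K^\times]=2p^{2d}$.
Write $\operatorname{Lie}(H)\otimes E=\prod_{\sigma\in\Sigma}\fg_\sigma$.
Choose $\mathfrak{sl}_2$-triples $(u_\sigma^+,h_\sigma,u_\sigma^-)$ in~$\fg_\sigma$ such that $T$ acts on $u_\sigma^\pm$ by characters $\alpha_\sigma^{\pm1}$.
The Casimir element is $\Omega_\sigma=u^-_\sigma u^+_\sigma+h_\sigma(h_\sigma+2)/4$.

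The data defining $\pi$ are, as in~\cite[Section~5]{DLH}, a central character $\psi$ of finite order, a level $\prod_{w\neq v}U_w$, and a smooth representation $\bigotimes_{w\neq v}\mathcal L_w$ of it on a finite free $\cO$-module.
Let $S$ consist of the $p$-adic places and the finite places where $D$ or these data ramify.
We use the Hecke operators away from~$S$; in the setting of~\cite{DLH} we include the operator at their auxiliary prime.
For $w\in S$, let $R_w$ be the fixed determinant lifting ring of $\bar r|_{\Gal_{F_w}}$.
If $w\mid p$ and $w\neq v$, we take $\mathcal L_w$ to be a lattice in a type, and replace $R_w$ with its potentially semistable quotient of that type and Hodge--Tate weights $0,1$.

We assume hypothesis~(1) throughout.
Let $\Pi_D$ be the $\fm$-part of the Banach space of continuous forms with these data.
Let $D'$ be obtained from~$D$ by changing the invariants at~$v$ and at one real place.
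We use the notation $H,T,\fg_\sigma$ for $D'_v$ as well.
The $\fm$-part of the completed $H^1$ of the Shimura curve of~$D'$, with the same data, has the form $V\otimes_\bT\Pi_{D'}$, see~\cite[Section~5]{Sch2}.
Here $\bT$ is the completed Hecke algebra of $\Pi_D\oplus\Pi_{D'}$, and $V$ is a representation of $\Gal_F$, free of rank two over~$\bT$, whose traces generate~$\bT$.
The duals $M_D,M_{D'}$ of the unit balls are finite free over $\cO\ps H$, and $M_D/\fm M_D=\pi[\fm]^\vee$.
At an eigenform of weight $\bigotimes_\sigma(\Sym^{2k_\sigma}\otimes\det^{-k_\sigma})$, the $\sigma$-Hodge--Tate weights of~$V$ are $k_\sigma$ and $-1-k_\sigma$; the cyclotomic character has weight~$1$.

Since $(M_D)_H$ is $\cO$-free and nonzero, we may fix a maximal ideal $\fp\subset\bT[1/p]$, with residue field~$E$, such that $\Pi_D[\fp]$ has nonzero smooth vectors.
They form a representation $\pi_v^{\oplus\mu}$ with $\pi_v$ irreducible.
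This defines~$\mu$.

\section{Modules over Iwasawa algebras.}

\subsection{Filtrations.}\label{filtrations}
Let $(\xi_a)$ be a $\bZ_p$-basis of $W(k_K)$, with dual basis $(\xi_a^*)$ for the trace.
Put $(U_1,U_2,U_3)=(\Theta,\Theta j,\varpi_Kj)$ and
\[
b_{n,i,a}=\exp(p^2\xi_a\varpi_K^iU_n)-1\in\cO\ps H\qquad(0\leq i<e).
\]
Fix a rational $w_0$ with $0<w_0-\frac1{p-1}<\frac1{2e}$.
Give $b_{n,i,a}$ the weight $w_0+i/e$ if $n=1,2$, and $w_0+(i+\frac12)/e$ if $n=3$.
All weights lie strictly between $\frac1{p-1}$ and $\frac p{p-1}$.
This defines the filtration of $\Lambda=\bF\ps H$ used in~\cite{Sor,Zha2}.
Writing $b$ also for its symbol in $B=\gr\Lambda$, we put
\[
P_\iota=\sum_{i,a}\iota(\xi_a^*)\,b_{1,i,a}\,X^{e-1-i},
\]
and define $Q_\iota,W_\iota$ in the same way with $n=2,3$.
The coefficients of the $P_\iota$ generate $\bF[P]=\gr\bF\ps{T_0}$.

Let $R=\cO\ps{x_1,\dots,x_s}$.
For rational $\delta>0$ and $0<\epsilon\leq1/3$, define on $R\ps H$
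\[
v_{\delta,\epsilon}\Bigl(\sum c_{\alpha\beta}x^\alpha b^\beta\Bigr)=\min\bigl(v_p(c_{\alpha\beta})+\delta|\alpha|+\epsilon\,w(\beta)\bigr),
\]
where $w(\beta)$ is the weight of the ordered monomial~$b^\beta$.
Since $[H,H]\subset H^{p^2}$, this is a valuation with commutative graded ring $B[x,\varpi]$.
Let $\cD_{\delta,\epsilon}$ be the completion of $R\ps H[1/p]$; it contains $\operatorname{Lie}(H)$.
For $\kappa\in\bQ_{>0}$, the notation $\gr_\kappa$ refers to the filtration of $R\ps H/\varpi$ by $\kappa|\alpha|+w(\beta)$.
For $\kappa=\infty$ it refers to the lexicographic order on $(|\alpha|,w(\beta))$.
Finitely generated modules are filtered as quotients of free modules; supports and cycles do not depend on this choice.

The case $R=\cO$ of the next lemma is in~\cite{Sor}.

\begin{lemma}\label{standard}
Let $M$ be a finitely generated $R\ps H$-module without $\varpi$-torsion.
If $\kappa<\infty$, let $\delta=\kappa\epsilon$ with $\epsilon$ small enough.
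If $\kappa=\infty$, let $\delta$ be small enough, and $\epsilon$ small enough in terms of~$\delta$.
Then
\[
\gr_{\delta,\epsilon}M=\gr_\kappa(M/\varpi)[\varpi],\qquad\gr(\cD_{\delta,\epsilon}\otimes M)=\gr_\kappa(M/\varpi)[\varpi^{\pm1}].
\]
\end{lemma}
\begin{proof}
Order the monomials $\varpi^ix^\alpha b^\beta$ first by~$i$, and then as for~$\gr_\kappa$.
This gives a filtration by closed ideals, with well-ordered index set.
The graded module of~$M$ is $\gr_\kappa(M/\varpi)[\varpi]$, because $M$ has no $\varpi$-torsion.
A filtered map that is surjective on graded modules is surjective on each $\Fil^\gamma$: by compactness, a coset of the image of $\Fil^\gamma$ contains an element of largest valuation, and this can only be zero.
Hence there is a filtered free resolution $L_2\to L_1\to L_0\to M\to0$ whose graded sequence is exact.

For $(\delta,\epsilon)$ as stated, the finitely many matrix entries have the same symbols for $v_{\delta,\epsilon}$, and the finitely many inequalities between their degrees and those of the basis vectors persist.
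So $L_\bullet$ is filtered for $v_{\delta,\epsilon}$, with the same graded complex.
The same holds for $\cD_{\delta,\epsilon}\otimes L_\bullet$, with $\varpi$ inverted.
Since $v_{\delta,\epsilon}$ is discrete, exactness at $\gr L_1$ implies that $L_1\to L_0$ is strict in both cases.
\end{proof}

\subsection{Casimir elements and the Hitchin map.}
Write $\Phi_\iota=\sum_m\Phi_{\iota,m}X^m$.
The following computation is due to Sorgdrager.

\begin{lemma}\label{casimir}
Let $\epsilon=p^{-N}$ with $f\mid N$, and let $\sigma\in\Sigma$ induce $\iota$ on~$k_K$.
Then $v_{\delta,\epsilon}(\Omega_\sigma)=-2N+O(1)$, and a scalar multiple of $\Omega_\sigma$ has symbol $\sum_m\gamma^m\Phi_{\iota,m}^{p^N}$, where $\gamma$ is the symbol of $\sigma(\varpi_K)$.
\end{lemma}
\begin{proof}
Let $g$ be the Eisenstein polynomial of~$\varpi_K$.
The dual basis of $(\xi_a\varpi_K^i)$ is $(\xi_a^*g_i/g'(\varpi_K))$, where $g(X)/(X-\varpi_K)=\sum g_iX^i$, so that $g_i\equiv\varpi_K^{e-1-i}$ modulo~$p$.
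The $\sigma$-component of $U_n$ therefore satisfies
\[
p^2\sigma(g'(\varpi_K))\,U_{n,\sigma}=\sum_{i,a}\sigma(\xi_a^*g_i)\log(1+b_{n,i,a}).
\]
By the bounds on the weights, the unique dominant term of $\log(1+b)$ is $p^{-N}b^{p^N}$.
So $p^N$ times the right-hand side has symbol $P_\iota(\gamma)$, $Q_\iota(\gamma)$ or $W_\iota(\gamma)$, with the coefficients raised to the power~$p^N$.
Now use
$4\sigma(\zeta\varpi_K^2)\Omega_\sigma=U_{3,\sigma}^2+\sigma(\varpi_K)(\sigma(\zeta)U_{1,\sigma}^2-U_{2,\sigma}^2)$.
\end{proof}

Note that $\Phi_{\iota,0}=W_\iota(0)^2$.
Let $\mathsf h:\Spec B\to\mathbb A^{2d}$ have coordinates $W_\iota(0)$ and $\Phi_{\iota,m}$ for $m\geq1$.
It is a variant of the system in~\cite[Chapter~IIIa]{Mum}.

\begin{lemma}\label{hitchin}
The ring $B/J$ is free of rank $4^d$ over $\bF[P]$.
The map $\mathsf h$ is flat, and $\cZ(B/J)=2^f[\mathsf h^{-1}(0)]$.
There is a nonzero weighted homogeneous polynomial $\Delta$ in the $\Phi_{\iota,m}$ such that the fibres of~$\mathsf h$ over $\Delta\neq0$ are geometrically integral.
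\end{lemma}
\begin{proof}
We may work over $\overline\bF$ with a single~$\iota$.
If $P=\Phi=0$ then $W^2=XQ^2$, so $W=Q=0$ by parity of degrees.
Hence the coefficients of $P$ and $\Phi$ form a regular sequence of $e$ linear forms and $2e$ quadrics.
This gives everything except the last statement (the first is also in~\cite{Zha2}).

Write $\iota(\zeta)P^2-Q^2=YY'$ by a linear change of variables.
Consider the dense open set where $\deg\Phi=2e-1$ and $XY$ has $e$ distinct roots $0,X_1,\dots,X_{e-1}$, none a root of~$\Phi$.
Fix $\Phi$ and $W(0)$.
A point of this open set is then given by the leading coefficient of~$Y$ and the unordered points $(X_i,W(X_i))$ of the integral curve $W^2=\Phi(X)$.
Indeed, $W$ is recovered by interpolation, and $Y'=(\Phi-W^2)/XY$.
So this part of the fibre is open in the product of $\mathbb G_m$ and a symmetric power of the curve.
It is dense in a general fibre, by dimension, and the fibres are complete intersections.
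Hence a general fibre is integral.
The exceptional locus is stable under the weighted $\mathbb G_m$-action, which gives~$\Delta$.
\end{proof}

\subsection{A Quillen lemma.}
Put $K_0=\bF(\!(\lambda)\!)$.
Let $\cA^\circ$ be a $\lambda$-adically complete, $\lambda$-torsion free $\bF\ps\lambda$-algebra such that $\cA^\circ/\lambda$ is commutative and of finite type over~$\bF$.
Let $\cA=\cA^\circ[1/\lambda]$.
Multiplicative subsets of $\cA^\circ/\lambda$ lift to Ore sets modulo every power of~$\lambda$.
Localizing and completing gives exact functors $(-)_g$ and $(-)_\eta$ on finitely generated modules, for an element~$g$ or a prime~$\eta$ of $\cA^\circ/\lambda$.
The next proof is modelled on~\cite[Section~8]{AW}.

\begin{lemma}\label{quillen}
Let $\cM\neq0$ be a finitely generated $\cA$-module with commuting endomorphisms $x_1,\dots,x_s$.
Then $\cM$ has a nonzero quotient on which $K_0[x_1,\dots,x_s]$ acts through a finite field extension of~$K_0$.
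\end{lemma}
\begin{proof}
By induction on~$s$, it suffices to find, for one endomorphism~$x$, a nonzero element of the polynomial ring $K_0[x]$ that is not surjective on~$\cM$.
Suppose there is none.
As $\cM$ is Noetherian, all nonzero polynomials then act bijectively.
This persists after localization and after finite extension of~$K_0$.
Choose a lattice $L\subset\cM$ and a minimal prime $\eta$ of the support of $L/\lambda$.
The length $\ell$ of $L_\eta/\lambda$ is the same for all lattices.

Suppose that $u\in K_0[x]$ preserves $L'_\eta$ for a lattice~$L'$.
It acts on the $\eta$-adic graded module of $L'_\eta/\lambda$, a vector space of dimension $\ell$ over~$k(\eta)$.
We claim that its eigenvalues are algebraic over~$\bF$.
Indeed, $u$ preserves $L'_g$ for some $g\notin\eta$.
If an eigenvalue is transcendental, then $L'_g/\lambda$ is not torsion over $\bF[u]$.
By generic freeness, some $q(u)\in\bF[u]$ is injective but not surjective on $L'_g/\lambda$.
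Then $L'_g/q(u)$ is nonzero and $\lambda$-torsion free, a contradiction.
The eigenvalues have degree at most~$\ell$ over the finitely generated field $k(\eta)$, so they lie in a finite field $\bF_1$ depending only on $\eta$ and~$\ell$.

Let $v$ be the operator valuation for~$L_\eta$, with $v(\lambda)=1$, and let $\omega(u)=\lim v(u^n)/n$.
This defines a norm on $K_0[x]$, since nonzero elements are invertible.
If $u$ is not power-bounded, the lattices $\sum_{i\leq n}u^iL_\eta$ increase strictly.
Counting lengths gives $\min_{i\leq n}v(u^i)\leq-n/\ell$, whence $\omega(u)\leq-1/\ell$.
So $\omega(u)\geq0$ implies that $u$ is power-bounded.
Applying the same bound to the elements $\lambda^bu^a$ shows that $\omega$ takes values in $\frac1{\ell!}\bZ$.

Let $u_1,\dots,u_n$ be $\bF$-linearly independent in $\{\omega\geq\gamma\}/\{\omega>\gamma\}$.
After adjoining $\lambda^{1/\ell!}$, the elements $\lambda^{-\gamma}u_i$ preserve a common~$L'_\eta$.
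Simultaneous triangularization gives an $\bF$-linear map from their span to~$\bF_1^\ell$.
It is injective, because an element with nilpotent reduction has $\omega>0$.
So $n$ is bounded, and $\{\omega\geq0\}/\{\omega\geq1\}$ is finite.
This is impossible for a norm on an infinite-dimensional $K_0$-vector space.
\end{proof}

\section{Characteristic cycles in families.}

\begin{defn}\label{family}
A \emph{family} over $R=\cO\ps{x_1,\dots,x_s}$ is an $R\ps H$-module $M$ such that:
\begin{enumerate}
\item $M$ is finite free over $\cO\ps{y_1,\dots,y_t}\ps H$ for some $y_i\in\fm_R$;
\item there are power series $c_\sigma(x)$, converging on the open unit polydisc, such that $\Omega_\sigma-c_\sigma$ kills $\cD_{\delta,\epsilon}\otimes M$ for all $\sigma,\delta,\epsilon$.
\end{enumerate}
It is \emph{balanced} if $M\neq0$ and $s-t=2d$.
\end{defn}

Condition~(2) is preserved by base change along local maps of power series rings.
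The following criterion is essentially that of~\cite{DPS}.

\begin{lemma}\label{criterion}
Assume condition~(1).
Suppose that, for each irreducible algebraic representation $L$ of $\prod_\sigma\PGL_2$, the function $c_\sigma$ acts on the coherent sheaf attached to $M\otimes_{\cO\ps H}L$ by the eigenvalue of $\Omega_\sigma$ on~$L$.
Then condition~(2) holds.
\end{lemma}
\begin{proof}
View $M$ as a free module over the Iwasawa algebra of $H'=\bZ_p^t\times H$.
Some power of $\fm_R$ maps $M$ into $\fm_{\cO\ps{H'}}M$.
Hence $c_\sigma$ acts on $D(H')\otimes M$, where $D(H')$ is the distribution algebra.
The $D(H')$-linear endomorphism $\Omega_\sigma-c_\sigma$ vanishes after tensoring with each~$L$.
It is therefore zero, since the matrix coefficients of the~$L$ span a dense subspace of the locally analytic functions on~$H$.
Now apply the continuous map $D(H')\otimes M\to\cD_{\delta,\epsilon}\otimes M$.
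\end{proof}

In particular, $M_D$ and $M_{D'}$ are families, with $t=0$, over any $R$ surjecting onto~$\bT$.
One takes for $c_\sigma$ a lift of minus the determinant of the $\sigma$-Sen operator of~$V$, which is an analytic function by~\cite{BC}.

\subsection{Finiteness over the torus.}

\begin{prop}\label{finite}
Let $M$ be a family.
\begin{enumerate}
\item A power of $J$ kills $\gr(M/\fm_RM)$.
\item For $\epsilon\ll\delta\ll1$ there are finitely many $m_i\in M$ and $\gamma_i\in\bQ$ with $\Fil^\gamma M=\sum_i\Fil^{\gamma-\gamma_i}(R\ps{T_0})\,m_i$ for all~$\gamma$.
\item If $M$ is balanced, it is finite free over $R\ps{T_0}$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a small~$\delta$, and let $\epsilon=p^{-N}$ with $N$ a large multiple of~$f$.
The valuation of $c_\sigma$ does not depend on~$N$.
So $\Omega_\sigma-c_\sigma$ has the same symbol as $\Omega_\sigma$, by Lemma~\ref{casimir}.
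This symbol kills $\gr_\infty(M/\varpi)[\varpi^{\pm1}]$, by Lemma~\ref{standard}.
Hence each $\Phi_{\iota,m}^{p^N}$ kills $\gr_\infty(M/\varpi)$.
Its part of degree zero in~$x$ is $\gr(M/\fm_RM)$, which proves~(1).
By Lemmas~\ref{standard} and~\ref{hitchin}, $\gr_{\delta,\epsilon}M$ is finite over $\bF[P,x,\varpi]$.
Lifting generators proves~(2).

For~(3), call a finitely generated $\Lambda$-module \emph{small} if its graded module is finite over $\bF[P]$.
Let $\cK=\bF\otimes^{\mathbb L}_RM$.
By the Koszul resolution and Artin--Rees, its homology modules are subquotients of sums of copies of some $M/\fm_R^kM$, so they are small.
We have $\bF\otimes^{\mathbb L}_\Lambda\cK=\bF\otimes_R^{\mathbb L}M_H$, and $M_H$ has projective dimension $s-t=2d$ over~$R$.
So $\cK$ is represented by finite free $\Lambda$-modules in homological degrees $0,\dots,2d$.

Recall that $\gr\Ext^i_\Lambda(N,N')$ is a subquotient of $\Ext^i_B(\gr N,\gr N')$.
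Thus $\cK^*=\operatorname{RHom}_\Lambda(\cK,\Lambda)$ has small cohomology, in degrees at most~$2d$.
Put $N'=\bF\otimes_{\bF\ps{T_0}}\Lambda$, so that $\gr N'=B/(P)$.
If $N$ is small, the annihilator of $\gr N$ contains a $B/(P)$-regular sequence of length~$2d$.
Hence $\Ext^i_\Lambda(N,N')=0$ for $i<2d$.
It follows that
\[
\bF\otimes^{\mathbb L}_{R\ps{T_0}}M=\operatorname{RHom}_\Lambda(\cK^*,N')
\]
has no homology in positive degrees.
As $M$ is finite over $R\ps{T_0}$, it is free.
\end{proof}

\subsection{Deformation to a general Hitchin fibre.}

\begin{thm}\label{proportional}
Let $M$ be a balanced family, of rank $\rho$ over $R\ps{T_0}$.
Then
\[
\cZ(\gr(M/\fm_RM))=4^{-d}\rho\cdot\cZ(B/J).
\]
\end{thm}
\begin{proof}
\emph{Step 1: choice of a curve.}
Give $\lambda$ the weight $1/n$, where $n$ is a common denominator of the weights.
Let $\cA$ be the resulting completion of $\Lambda\ps\lambda[1/\lambda]$, so that $\cA^\circ/\lambda\cong B$.
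The module $M_0=M/(\varpi,y_1,\dots,y_t)$ is nonzero and finite free over~$\Lambda$.
Apply Lemma~\ref{quillen} to $\cA_\Delta\otimes_\Lambda M_0$, on which the $x_i$ are topologically nilpotent.
Enlarging~$\bF$ and renaming the uniformizer, we write the resulting finite extension again as $\bF(\!(\lambda)\!)$, where $\lambda$ now has some weight $\kappa\in\bQ_{>0}$.
We obtain a local map $R\to\bF\ps\lambda$.
Lift it to $R\to\cO\ps\lambda$, let $M'$ be the base change of~$M$, and put $\cG=\gr_\kappa(M'/\varpi)$.

By construction $\cA_\Delta\otimes M'\neq0$.
So $\lambda\Delta$ is not nilpotent on~$\cG$.
Otherwise a power of a lift of~$\Delta$ would map the generators of $\cA_\Delta\otimes M'$ into $\lambda$ times the lattice they span, and this module would vanish by Nakayama's lemma.

\emph{Step 2: the support of $\cG$.}
By Proposition~\ref{finite}(3), the sequence $\varpi,\lambda$ is regular on~$M'$.
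Apply Lemmas~\ref{standard} and~\ref{casimir} with $\epsilon=p^{-N}$ and $\delta=\kappa\epsilon$, for a large~$N$.
In the symbol of $\Omega_\sigma-c_\sigma$, the coefficient of each power of~$\varpi$ kills~$\cG$.
Now $c_\sigma$ is a series in the single variable~$\lambda$, so the coefficients of its symbol are monomials in~$\lambda$.
Since $\lambda$ is not nilpotent on~$\cG$, we must have $v_{\delta,\epsilon}(c_\sigma)\geq v_{\delta,\epsilon}(\Omega_\sigma)$.
We obtain homogeneous relations
\[
(\Phi_{\iota,m}^{p^N}-a_{\iota,m}\lambda^{n_m})\,\cG=0\qquad\text{for all }\iota,m,
\]
with $a_{\iota,m}\in\bF$ and $n_m>0$.

Work over~$\overline\bF$.
On the part of the support where $\lambda=1$, the $\Phi_{\iota,m}$ are constant, and $\Delta\neq0$ by Step~1.
This leaves finitely many values $a$ of~$\mathsf h$.
Let $\Gamma_a\subset\mathbb A^1\times\mathbb A^{2d}$ be the closure of the weighted $\mathbb G_m$-orbit of $(1,a)$.
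The support of~$\cG$ is contained in the union of the schemes $Y_a=(\mathrm{id}\times\mathsf h)^{-1}(\Gamma_a)$.
By Lemma~\ref{hitchin}, each $Y_a$ is integral of dimension $d+1$.

\emph{Step 3: specialization.}
The curve $\Gamma_a$ meets $\lambda=0$ only at the origin.
By flatness of~$\mathsf h$, the intersection cycle of $Y_a$ with $\lambda=0$ is a multiple of $[\mathsf h^{-1}(0)]$.
So the same is true of $\cZ(\cG/\lambda\cG)-\cZ(\cG[\lambda])$, which is the intersection of the $(d+1)$-dimensional cycle of~$\cG$ with $\lambda=0$.
This difference is the Euler characteristic of the first page of the spectral sequence of the filtered complex $M'/\varpi\xrightarrow{\lambda}M'/\varpi$.
The spectral sequence stabilizes by Artin--Rees, and $\lambda$ is injective.
So the difference equals $\cZ(\gr(M/\fm_RM))$.
This cycle is therefore a rational multiple of $\cZ(B/J)$.
The two cycles have degrees $\rho$ and $4^d$ over $\bF[P]$, which determines the multiple.
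\end{proof}

\section{Toric multiplicities.}

In this section we prove the following.

\begin{thm}\label{toric}
For every smooth character $\chi$ of~$T$ extending~$\psi_v$, we have
\[
\dim_E\Hom_T(\chi,\Pi_D[\fp])=2^{2d-1}\mu.
\]
\end{thm}

Let $A$ be the completion of $\bT[1/p]$ at~$\fp$.
Fix $\sigma\in\Sigma$, and drop it from $u_\sigma^\pm$ and~$h_\sigma$.
For $*\in\{D,D'\}$, $I\subset\Sigma$ and $k\in\bZ$, let $\cV_*^I(k)$ be the space of locally analytic vectors in~$\Pi_*$ on which $T$ acts by $\chi\alpha_\sigma^k$, and which are killed by a power of~$\fp$ and by $\fg_\tau$ for all $\tau\in I$.
We omit $I$ when it is empty.
By Proposition~\ref{finite}(2), this space is the Matlis dual of a finite $A$-module.
On it, $\Omega_\sigma$ acts as $c_\sigma\in A$.

\subsection{Raising and lowering operators.}

\begin{lemma}\label{surjective}
Every $T$-eigenvector in $\Pi_*[\fp^n]$ is locally analytic.
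If $\sigma\notin I$, the maps $u^\pm:\cV_*^I(k)\to\cV_*^I(k\pm1)$ are surjective, and there are exact sequences
\[
0\to\cV_*^{I\cup\{\sigma\}}(0)\to\cV_*^I(0)[u^\pm]\xrightarrow{u^\mp}\cV_*^I(\mp1)[u^\pm]\to0.
\]
\end{lemma}
\begin{proof}
Exactness on the left is clear.
We first prove the surjectivity statements without the condition at~$\fp$.
The space $\Pi_*^{\mathrm{la}}$ is a sum of copies of the locally analytic functions on~$H$.
Eigenvectors for~$T$ form a direct summand of those for any open subgroup, so the question is local.
On the $\sigma$-factor use the coordinates
$\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&z'\\0&1\end{smallmatrix}\right)\diag(1,a)$.
An eigenfunction has the form $a^{-k}\phi(z,z')$, with the other embeddings as parameters.
We have $u^+=a^{-1}\partial_{z'}$, and $u^-$ acts on functions of~$z$ by $a\partial_z$.
The statements for one sign follow by integrating power series, and those for the other by symmetry.

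An eigenspace for~$T$ in $\Pi_*$ is the dual of a quotient $N$ of~$M_*$ that is finite over~$R$.
We claim that an eigenvector $\ell$ is locally analytic if and only if, for some $\delta>0$,
\[
v_p(\ell(x^\alpha m))\geq\delta|\alpha|-O(1)\qquad\text{for all }m\in M_*\text{ and all }\alpha.
\]
By Amice's theorem, local analyticity means that $v_p(\ell(b^\beta m))\geq\epsilon\,w(\beta)-O(1)$ for some $\epsilon>0$.
This implies the displayed bound, because a power of~$\fm_R$ maps $M_*$ into $\fm_{\cO\ps H}M_*$.
The converse follows from Proposition~\ref{finite}(2), after decreasing $\delta$ and taking $\epsilon$ small in terms of the eigencharacter.
This proves the claim, and with it the first assertion of the lemma.

These estimates are uniform in~$\ell$.
They identify the locally analytic eigenvectors topologically with the dual of the global sections of the coherent sheaf $N^{\mathrm{rig}}$.
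The $u_\tau^\pm$ are thus transposes of maps of coherent sheaves, and their joint kernels are dual to cokernels.
The surjections found above give injections of coherent sheaves.
These remain injective on completed stalks at~$\fp$, and Matlis duality gives the lemma.
\end{proof}

\subsection{The Fontaine operator.}
View $E\subset\Cp$ as an extension of~$K$ through~$\sigma$, and put $B_2=B_{\mathrm{dR}}^+/t^2$.
Statements about $V_A=V\otimes_\bT A$ are meant modulo arbitrary powers of~$\fp$.
The Sen operator of $V_A\otimes_E\Cp$ has eigenvalues $s$ and $-1-s$, with $s\in\fm_A$ and $c_\sigma=s(1+s)$.
Consider the vectors in $V_A\otimes_EB_2$ on which $\Gal_E$ acts unipotently through its cyclotomic quotient.
By~\cite{Fon}, they form a free $A$-module with a basis $v_0,tv_1$, where $v_0,v_1$ reduce to an eigenbasis for these two eigenvalues.
The derivative of the Galois action has the form
\begin{equation}\label{nabla}
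\nabla v_0=s\,v_0+\nu_\sigma\,tv_1,\qquad\nabla(tv_1)=-s\,tv_1,
\end{equation}
with $\nu_\sigma\in A$.
The formation of this module is exact, and compatible with restriction to open subgroups of inertia.

\begin{lemma}\label{selmer}
The elements $c_\sigma,\nu_\sigma$, for $\sigma\in\Sigma$, generate~$\fm_A$.
\end{lemma}
\begin{proof}
Modulo these elements, $V_A$ is de Rham at~$v$, by~\eqref{nabla}.
It is de Rham at the other $p$-adic places by~\cite{Kis}, since weight and level are fixed there.
So the tangent space of the quotient embeds in the geometric Selmer group of $\ad^0(V_A/\fp)$.
This equals $H^1_f$, because the local components of a cuspidal representation are generic.
By~\cite[Section~5]{NT}, $H^1_f$ vanishes unless the eigenform has CM by a subfield of $F(\zeta_{p^\infty})$, which hypothesis~(1) excludes.
\end{proof}

\subsection{Principal parts along CM points.}

\begin{prop}\label{factorization}
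Let $\sigma\notin I$.
After extending scalars to~$\Cp$, there are $A$-linear isomorphisms
\[
\partial_0:\cV_D^I(0)[u^+]\to\cV_{D'}^I(1)[u^-],\qquad\partial_1:\cV_D^I(-1)[u^+]\to\cV_{D'}^I(0)[u^-]
\]
such that $u^+\partial_1u^-$ equals $\nu_\sigma\partial_0$ up to a nonzero constant.
\end{prop}

Let $\widetilde X$ be the Shimura curve of~$D'$ over~$\Cp$, with small tame level and infinite level at~$p$.
(If $D'=M_2(\bQ)$, compactify it and use the pro-Kummer-\'etale site.)
Let $\widetilde H^i$ be its completed cohomology, and $\cF$ its sheaf of locally analytic functions.
Pull back, through the Hodge--Tate period map, the coordinate $y$ on $\mathbb P^1$ for which $u^+=\partial_y$ and $u^-=-y^2\partial_y$.
Rodr\'iguez Camargo~\cite[Section~1.1]{RC} proves:
\begin{enumerate}
\item[(a)] $H^i(\widetilde X,\cF)=(\widetilde H^i\widehat\otimes\Cp)^{\mathrm{la}}$;
\item[(b)] $u^--yh-y^2u^+$ kills~$\cF$, so $\theta=h+2yu^+=2y^{-1}u^--h$ is an endomorphism of~$\cF$;
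\item[(c)] on classes with smooth central character, the Sen operator is~$\theta/2$.
\end{enumerate}
The isomorphism~(a) comes from the primitive comparison theorem~\cite{Sch1}.
By d\'evissage, that theorem also gives $H^1(\widetilde X,\BdR/t^2)=\widetilde H^1\widehat\otimes B_2$.

The point $y=0$ is fixed by the non-split torus~$T$, so $Z=\{y=0\}\subset\widetilde X$ lies in the basic locus.
By~\cite{Car,BZ}, this locus is uniformized over~$\breve E$, with uniformizing group~$D^\times$, by the Lubin--Tate or Drinfeld space $\cM$ of infinite level.
By~\cite{SW}, $\cM$ classifies modifications $\mathcal E'\hookrightarrow\mathcal E$ of length one between two semistable bundles of rank two on the Fargues--Fontaine curve of~$K$.
Their automorphism groups $D_v'^\times$ and $D_v^\times$ act on the right and on the left respectively.
The fibre of~$\cM$ over $y=0$ is a $D_v^\times$-torsor.
By Skolem--Noether, it contains a modification $z_0$ commuting with $K(\Theta)$.
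This identifies $Z$ with the Shimura set of~$D$ at infinite level, compatibly with $T$ and with the groups away from~$v$.
Each $\xi\in(D\otimes\mathbb A_F^\infty)^\times$ gives a chart of~$\widetilde X$ around the corresponding point of~$Z$, modelled on a neighbourhood of $z_0$ in $\cM/K^\times$.
The centre and the other $p$-adic places contribute a $p$-adic Lie group as a direct factor of these charts.
Its coordinates are only parameters, and we omit them.

Complete the universal modification at the points indexed by $\tau\in\Sigma$, using bases of the two isocrystals over~$\breve E$ in which $T$ is diagonal.
We get matrices $\wp_\tau\in M_2(\BdR)$ that are equivariant for both groups and invariant under inertia.
The determinant of $\wp_\sigma$ generates~$(t)$, the other $\wp_\tau$ are invertible, and all are diagonal at~$z_0$.
Write $n(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$.
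Near~$z_0$ we then have, up to scalars,
\[
\wp_\sigma=k_\sigma\diag(1,t_0)\,n(y),\qquad\wp_\tau=k_\tau\wp_\tau(z_0)\quad(\tau\neq\sigma).
\]
Here $t_0$ is a constant generator of $tB_{\mathrm{dR}}^+$, the element $k=(k_\tau)$ of $\prod_\tau\PGL_2(\BdR)$ is near~$1$, and $y$ lifts the Hodge--Tate coordinate.
The pair $(k,y)$ is unique up to
\begin{equation}\label{ambiguity}
(k_\sigma,y)\mapsto(k_\sigma n(b),\,y-bt_0).
\end{equation}
We can normalize it by $k_\sigma=\left(\begin{smallmatrix}1&0\\z&a\end{smallmatrix}\right)$.
Modulo~$t$, the function $z$ is the Grothendieck--Messing period, which is $D_v'^\times$-invariant and is an \'etale coordinate at finite level.
Multiplying $\wp_\sigma$ on the right, we find that modulo~$t$
\begin{equation}\label{operators}
u^+=\partial_y,\qquad\theta=-2a\partial_a,\qquad u^-=y\theta-y^2\partial_y.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{factorization}]
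\emph{Step 1: stalks.}
We claim that the stalk of~$\cF$ at~$z_0$ is the ring of convergent power series in $z$ and $\eta=(a,y,(k_\tau)_{\tau\neq\sigma})$, taken modulo~$t$.
Such series are locally analytic, since $D_v'^\times$ acts algebraically on these coordinates.

Conversely, let $\phi$ be a germ.
Let $\phi(m,g)$ be the analytic continuation of $\phi(mg)$ to $g$ in a small affinoid subgroup of $\prod_\tau\PGL_2$.
This group acts on~$\eta$ with open orbits, and the stabilizer of $\eta(m)$ is generated by $u^--y(m)h-y(m)^2u^+$.
By~(b), for $g$ near~$1$ and $m$ near~$z_0$ we have $\phi(m,g)=\phi'(m,\eta(m)g)$, for a convergent power series $\phi'(m,\eta)$ in~$\eta$.
The identity $\phi(mg',g)=\phi(m,g'g)$ shows that its coefficients are invariant under a fixed open subgroup of~$H$.
They are therefore functions at finite level, hence power series in~$z$.
So $\phi(m)=\phi'(m,\eta(m))$ has the required form.

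A series vanishing on~$Z$ is divisible by~$y$, because the $D_v^\times$-orbit of~$z_0$ is Zariski dense in the germ of $\{y=0\}$.
Applying this to all $\partial_y$-derivatives shows that a germ determines its series.
The claim follows.

\emph{Step 2: the isomorphisms.}
Let $\cF(Z)$ be the sheaf of sections with at most a simple pole along~$Z$.
By Step~1, the map $g\mapsto g(\xi k)/y$ identifies the locally analytic functions $g$ on~$Z$ such that $u^+g=0$ with the sections of $\cF(Z)/\cF$.
Let $\partial g\in H^1(\widetilde X,\cF)$ be the image under the connecting map.
The map $\partial$ commutes with the groups away from~$v$, and twists the action of~$T$ by~$\alpha_\sigma$.
For $\tau\neq\sigma$ it intertwines the operators $u_\tau^\pm$ up to nonzero constants.
By~\eqref{operators},
\[
\theta\,\partial g=\partial(hg),\qquad u^-\bigl(g(\xi k)/y\bigr)=((h+1)g)(\xi k),
\]
and so $u^-\partial g=0$.

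Suppose that $\partial g=0$, so that $g$ comes from a global section $\phi$ of $\cF(Z)$.
Then $(h+1)g$ is the restriction to~$Z$ of $u^-\phi\in H^0(\widetilde X,\cF)$.
This space is killed by $\mathsf t=T_w^2-(1+\mathbf Nw)^2S_w$ for any unramified place~$w$, and $\mathsf t\notin\fp$.
Thus $\mathsf t(h+1)$ kills $\ker\partial$.
In the other direction, suppose that $x\in H^1(\widetilde X,\cF)$ satisfies $u^-x=0$.
Then $(\theta+h)x$ maps to $2y^{-1}u^-x=0$ in $H^1(\widetilde X,\cF(Z))$, so it lies in the image of~$\partial$.

The operators $\mathsf t(h+1)$ and $\theta+h$ are invertible on the spaces in question, and $\partial g\mapsto\mathsf t(h+1)g$ is well defined and equivariant.
So, for $i=0,1$, the map $\partial$ identifies $\cV_D^I(-i)[u^+]\otimes\Cp$ with the part of $V\otimes_\bT\cV_{D'}^I(1-i)[u^-]\otimes\Cp$ where $\theta=-2i$.
On these spaces $c_\sigma=0$, so $s=0$.
By~(c), the formula $\partial g=v_i\otimes\partial_ig$ defines the required isomorphisms.
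They are $A$-linear because the Hecke operators generate a dense subalgebra of~$\bT$.

\emph{Step 3: lifting modulo $t^2$.}
Let $G\in\cV_D(-1)$ satisfy $(u^+)^2G=0$.
On the complement of~$Z$ in each chart, consider the section
\[
\mathsf p(G)=\frac{(u^+G)(\xi k)}{y}-t_0\,\frac{G(\xi k)}{y^2}
\]
of $\BdR/t^2$.
Since $G(\xi k\,n(b))=G(\xi k)+b\,(u^+G)(\xi k)$, it is unchanged by~\eqref{ambiguity}.
These sections therefore glue, and define a \v Cech class $[G]\in\widetilde H^1\widehat\otimes B_2$.
The construction commutes with the groups away from~$v$ and twists the action of~$T$ by~$\alpha_\sigma$.
So $G\mapsto[G]$ is an $A$-linear map to $V\otimes_\bT\cV_{D'}(1)\otimes B_2$.
Modulo~$t$ we have $[G]=\partial(u^+G)$.
If $u^+G=0$, then $[G]=t_0\,u^+\partial G$, by~\eqref{operators}.

In normalized coordinates $\mathsf p(G)=\phi_0/y-t_0a\,\phi_1/y^2$, where $\phi_0,\phi_1$ are power series over~$E$ in $z$ and the classes of the~$k_\tau$, $\tau\neq\sigma$, modulo the diagonal torus.
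These classes, and the functions $z$, $y$ and $t_0a$, are rational functions over~$E$ of the entries of the~$\wp_\tau$.
Hence $[G]$ is fixed by any open subgroup of inertia that preserves finitely many charts covering~$Z$.

Now let $g\in\cV_D(0)[u^+]$.
By Lemma~\ref{surjective}, $g=u^+G$ for some $G$ as above.
By Galois invariance, $[G]=v_0\otimes\partial_0g+tv_1\otimes m$ for some~$m$, and $\nabla[G]=0$.
Then~\eqref{nabla} gives $sm=\nu_\sigma\partial_0g$, whence
\[
c_\sigma[G]=tv_1\otimes\nu_\sigma\partial_0g.
\]
On the other hand, $c_\sigma G=\Omega_\sigma G=u^-g$, which is killed by~$u^+$.
Therefore
\[
c_\sigma[G]=[u^-g]=t_0v_1\otimes u^+\partial_1u^-g.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{toric}.}
For $\sigma\notin I$, put $I'=I\cup\{\sigma\}$ and consider, over~$\Cp$, the maps
\begin{equation}\label{loop}
\cV_D^I(0)[u^+]\xrightarrow{u^-}\cV_D^I(-1)[u^+]\cong\cV_{D'}^I(0)[u^-]\xrightarrow{u^+}\cV_{D'}^I(1)[u^-]\cong\cV_D^I(0)[u^+].
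\end{equation}
The two arrows are surjective, with kernels $\cV_D^{I'}(0)$ and $\cV_{D'}^{I'}(0)$.
Their composite is a nonzero constant times~$\nu_\sigma$.
By surjectivity, so is their composite in the other order.
Hence $\nu_\sigma$ is surjective on each of the four spaces, and its kernel is an extension of $\cV_D^{I'}(0)$ and $\cV_{D'}^{I'}(0)$.
In particular, these two spaces are killed by $c_\sigma$ and~$\nu_\sigma$.

Put $A_I=E\ps{c_\tau,\nu_\tau:\tau\notin I}$, a formal power series ring.
By what precedes and Lemmas~\ref{selmer} and~\ref{surjective}, all the $\cV_*^I(k)$ are cofinite $A_I$-modules.
We show by descending induction on~$I$ that $\cV_*^I(0)$ is cofree, and that the sum $n_I$ of its coranks for $D$ and~$D'$ is $4^{d-|I|}\mu$, for every~$\chi$.

If $I=\Sigma$, the vectors are smooth, so they are classical and killed by~$\fp$.
They lie in $\pi_v^{\oplus\mu}$ and in $\pi_v'^{\oplus\mu}$, where $\pi'_v$ is the Jacquet--Langlands transfer of~$\pi_v$, or zero if there is none.
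The theorem of Tunnell and Saito~\cite{Tun,Sai} states that
$\dim\Hom_T(\chi,\pi_v)+\dim\Hom_T(\chi,\pi'_v)=1$.
So $n_\Sigma=\mu$.

Assume the statement for~$I'$.
Then the four spaces in~\eqref{loop} are cofree of corank $n_{I'}$ over $A_I/c_\sigma=A_{I'}\ps{\nu_\sigma}$.
The element~$j$ normalizes~$T$, replaces $\chi$ with its conjugate, and exchanges $u^+$ and $u^-$ up to scalars.
So the same holds for the four spaces obtained by changing all signs.
On $\cV_*^I(0)$ we have $c_\sigma=u^-u^+$.
By Lemma~\ref{surjective}, this operator is surjective, and there is an exact sequence
\[
0\to\cV_*^I(0)[u^+]\to\cV_*^I(0)[c_\sigma]\xrightarrow{u^+}\cV_*^I(1)[u^-]\to0.
\]
Thus $\cV_*^I(0)$ is cofree of corank $2n_{I'}$, for both values of~$*$.
This completes the induction.
Finally, by Lemmas~\ref{surjective} and~\ref{selmer}, the dimension in the theorem is the corank of $\cV_D(0)$, which is $2\cdot4^{d-1}\mu$.\qed

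\section{Global applications.}

Summing Theorem~\ref{toric} over the characters that are trivial on $T_0^{p^n}$ gives
\begin{equation}\label{count}
\dim_E\Pi_D[\fp]^{T_0^{p^n}}=4^d\mu\,p^{(n+2)d}\qquad(n\geq0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general}]
Proposition~\ref{finite}, applied to~$M_D$, gives the annihilation and the finite generation.
By Nakayama's lemma, \eqref{count} is a lower bound for the dimension of the $T_0^{p^n}$-invariants of $\pi[\fm]$.
Letting $n$ grow gives the bound on the rank.
So $\gr\pi[\fm]^\vee$ is finite and of positive rank over $\bF[P]$, and has dimension~$d$.
\end{proof}

\subsection{Patching.}
Put $R^v=\widehat\bigotimes_{w\in S\setminus\{v\}}R_w$.
We use the standard patching construction, as in~\cite[Section~5]{DLH} or~\cite{GN}; it needs neither genericity nor that $p$ be unramified.
It gives a power series ring $R_\infty$ over $R_v\widehat\otimes R^v$, a map $S_\infty\to R_\infty$ from a power series ring over~$\cO$, and an $R_\infty$-module $M_\infty$ with an action of~$D_v^\times$, such that:
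\begin{itemize}
\item $M_\infty$ is finite free over $S_\infty\ps H$, and $\dim R_\infty=\dim S_\infty+2d$;
\item $M_\infty\otimes_{S_\infty}\cO=M_D$, and $R_\infty$ surjects onto the Hecke algebra of~$M_D$;
\item for $L$ algebraic, $R_v$ acts on $M_\infty\otimes_{\cO\ps H}L$ through a reduced potentially semistable quotient with the corresponding Hodge--Tate weights.
\end{itemize}
By Lemma~\ref{criterion}, $M_\infty$ is a family over any power series ring surjecting onto~$R_\infty$.

\begin{lemma}\label{patched}
Under the hypotheses of Theorem~\ref{main}, there is a balanced family with special fibre $\pi[\fm]^\vee$, whose fibre at some $E$-point is dual to $\Pi_D[\fp]$.
\end{lemma}
\begin{proof}
Under hypotheses (1)--(3), $R_\infty$ is a power series ring over~$\cO$, and we take~$M_\infty$.

In the setting of~\cite{DLH}, genericity implies that $R_v$ is formally smooth, but $R^v$ may be singular.
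Let $H_v\supset H$ be an Iwahori subgroup, or the maximal compact subgroup if $D_v$ is not split.
Its irreducible representations over~$\bF$ are reductions of tame characters~$\chi$.
By~\cite[Section~4.1]{DLH}, if $\chi$ does not factor through the reduced norm, then $M_\infty(\chi)$ is zero or free of rank one over the base change to~$R_\infty$ of an $\cO$-flat quotient of~$R_v$.
For the other~$\chi$ it vanishes, because a generic $\bar r|_{\Gal_K}$ has no lift that is a twist of a semistable representation with weights $0,1$.
So every $M_\infty(\chi)$ is flat over~$R^v$.
By d\'evissage, so is $(M_\infty)_H$.
As $M_\infty$ is projective over $\cO\ps H$, it follows that it is topologically free over $R^v\ps H$.

Let $R$ and $M$ be the base changes of $R_\infty$ and $M_\infty$ along the point $R^v\to\cO$ defined by~$\fp$.
Then $R$ is a power series ring, and $M$ is projective over $\cO\ps H$.
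By flatness over~$R^v$, the $R$-module $M_H$ is Cohen--Macaulay of codimension~$2d$.
Choose a system of parameters $\varpi,y_1,\dots,y_t$ for it.
Then $M$ is finite free over $\cO\ps{y_1,\dots,y_t}\ps H$, so it is a balanced family with the required fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The family of Lemma~\ref{patched} is free over $R\ps{T_0}$, by Proposition~\ref{finite}(3).
Its rank is $\rho=4^d\mu\,p^{2d}$, by~\eqref{count}.
Theorem~\ref{proportional} gives the formula for the cycle.
Since $B/J$ is equidimensional, this formula and Theorem~\ref{general} determine the support.

Put $N=\pi[\fm]^\vee$.
It is free of rank~$\rho$ over $\bF\ps{T_0}$, so its $T_0^{p^{n-2}}$-coinvariants have dimension $4^d\mu\,p^{nd}$.
Because $\gr N$ is finite over $\bF[P]$, there is a constant $C$, independent of~$n$, such that $\Fil^{Cp^n}N$ maps to zero in these coinvariants.
If $g\in H^{p^k}$, then $g-1$ has weight at least $w_0p^k$.
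So, for $m$ large independently of~$n$, the group $H^{p^{n+m-3}}$ fixes all $T_0^{p^{n-2}}$-invariant vectors of $\pi[\fm]$.

Pro-$p$ subgroups of the centre act trivially on $\pi[\fm]$.
Modulo these, $1+p^n\cR_m$ contains $T_0^{p^{n-2}}$ and is contained in $T_0^{p^{n-2}}H^{p^{n+m-3}}$.
Hence $1+p^n\cR_m$ and $T_0^{p^{n-2}}$ have the same invariants, which proves the last assertion.
\end{proof}

\end{document}
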